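\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem{para}[thm]{--}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\spec}{spec}

\newcommand{\IA}{\mathbb{A}}
\newcommand{\IG}{\mathbb{G}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fab}{\textup{f-ab}}

\title[The Brauer--Manin obstruction on small open sets]{On the Brauer--Manin obstruction for small open subvarieties}
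\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every variety over every number field is a finite union of open subvarieties on which the Brauer--Manin condition cuts out exactly the rational points. This answers a question of Corwin and Schlank, who treated totally real and imaginary quadratic fields. We also prove the birational section conjecture with local conditions, due to Stix for those same fields, over all number fields and in all dimensions. The local conditions are needed only at a set of primes whose density may be taken arbitrarily small.
\end{abstract}

\maketitle

\section*{Introduction and overview}

Let $k$ be a number field with ring of ad\`eles $\bA_k$, and let $X$ be a variety over $k$, by which we mean a separated $k$--scheme of finite type. The rational points of $X$ lie in the set $X(\bA_k)^{\Br}$ of adelic points orthogonal to the Brauer group. This set can be nonempty when $X(k)$ is empty, and Poonen showed that passing to finite \'etale covers does not always remove the discrepancy \cite{Poonen}.

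One can pass to Zariski open subsets instead. They have larger Brauer groups and fewer adelic points. Corwin and Schlank asked whether the Brauer--Manin obstruction on the members of a sufficiently fine open cover always accounts for the absence of rational points \cite{CS}. They proved that it does if $k$ is totally real or imaginary quadratic, and gave evidence for the general case, partly based on the section conjecture. Their work builds on that of Liu and Xu \cite{LX}, who showed that the Brauer--Manin condition cuts out the rational points on subvarieties of split tori over $\IQ$. Our first result settles the question.

\begin{mainthm}\label{Thm:Main1}
Every variety over a number field $k$ has a finite cover by affine open subvarieties $U$ with the following property: for every $(x_v)\in U(\bA_k)^{\Br}$ there is a point $z\in U(k)$ such that $x_v=z$ for all finite places $v$. In particular, if $U(k)$ is empty then so is $U(\bA_k)^{\Br}$.
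\end{mainthm}

The cover is explicit. We shall see that the complement in $\IP^1_k$ of any set of more than $[k:\IQ]$ closed points has the stated property. The theorem does not decide the existence of rational points, which is impossible by \cite{BB}: the adelic points of an affine variety form a union over all finite sets of primes at which denominators are allowed.

Our second result says that most places can be ignored. Let $F$ be a CM field which is Galois over $\IQ$. We write $\Pi_F$ for the set of prime numbers whose decomposition groups in $\Gal(F|\IQ)$ do not contain complex conjugation, and $\Sigma_F$ for the set of places of $k$ above $\Pi_F$. If $F$ is imaginary quadratic, then $\Pi_F$ consists of the split primes, so it can be made to avoid any given finite set. If $q$ is a prime such that $2^r$ exactly divides $q-1$, with $r\geq1$, and $F$ is the subfield of $\IQ(\mu_q)$ of degree $2^r$, then $\Pi_F$ consists of the completely split primes and has density $2^{-r}$.

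For a set $\Sigma$ of finite places, let $\bA_\Sigma$ be the restricted product of the $k_v$ with $v\in\Sigma$. Let $U(\bA_\Sigma)^{\fab}$ be the set of points of $U(\bA_\Sigma)$ which lift to some twist of every $U$--torsor under a finite commutative $k$--group scheme.

\begin{mainthm}\label{Thm:Main2}
Let $F$ be a CM field which is Galois over $\IQ$. The cover in Theorem~\ref{Thm:Main1} can be chosen in such a way that each of its members also satisfies
$$U(\bA_{\Sigma_F})^{\fab}=U(k).$$
\end{mainthm}

The third result belongs to anabelian geometry. Write $\Gamma_E$ for the absolute Galois group of a field $E$. Let $X$ be geometrically integral, and let $s$ be a continuous section of $\Gamma_{k(X)}\to\Gamma_k$. We call $s$ \emph{geometric} if its image lies in a decomposition group of a valuation of $k(X)$ which is trivial on $k$ and has residue field $k$. For a smooth projective curve, such a valuation is the same as a rational point. The birational section conjecture predicts that every section is geometric.

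By work of Koenigsmann \cite{Koe05}, a section assigns to every function $t\in k(X)$ and every finite place $v$ a value $t_v\in\IP^1(k_v)$. We say that $t$ is \emph{$\Sigma$--adelic} for $s$ if, for all but finitely many closed points $b$ of $\IP^1_k$, the family $(t_v)_{v\in\Sigma}$ is an $\bA_\Sigma$--point of $\IP^1\setminus b$. Stix proved the conjecture for curves under a condition of this kind at all places, provided $k$ is totally real or imaginary quadratic (\cite{Stix}, Theorem A). His proof in the totally real case uses modularity. Bresciani proved the conjecture over all number fields under a different hypothesis, namely that the section remains birationally liftable after adjoining a variable to $k$ \cite{Bresciani}.

\begin{mainthm}\label{Thm:Main3}
Let $X$ be a geometrically integral variety over a number field $k$, and let $F$ be a CM field which is Galois over $\IQ$. A section $s$ of $\Gamma_{k(X)}\to\Gamma_k$ is geometric if and only if every $t\in k(X)$ is $\Sigma_F$--adelic for $s$. If $X$ is a curve, it suffices that one nonconstant function be $\Sigma_F$--adelic.
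\end{mainthm}

This falls short of the birational section conjecture itself: I cannot show that the local condition holds for every section.

The obstacle over a general number field is the unit group. The Brauer--Manin condition shows that the value of an invertible function at an adelic point lies in the completion of $k^\ast$. Its valuations then determine it only up to an element of $\cO_k^\ast\otimes\widehat\IZ$, about which very little can be said. We remove this ambiguity by taking norms, either to $\IQ$ or to a CM field, where we also divide by the complex conjugate. One norm retains little information. The norms of $t-a$ for sufficiently many $a$, however, determine the characteristic polynomial of the local values of $t$. These values are therefore algebraic, and Chebotarev's theorem makes them rational.

Restriction of scalars has been used for a similar purpose in Chabauty's method, following an idea of Wetherell, by Siksek \cite{Siksek} and Triantafillou \cite{Tri}. The way in which we count points at infinity is that of Runge's method, as in \cite{Levin}. Tori with finitely many integral points underlie the results of \cite{LX} and \cite{CS}. The difference here is that our tori are quotients of a Weil restriction to $\IQ$, and do not come from tori over $k$.

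\vspace{3mm}
\noindent{\bf Overview:} Section \ref{Sec:Completion} collects what we need about the completed multiplicative group of a number field. In section \ref{Sec:Kummer} we isolate a condition on local points which follows from both obstructions considered above. Sections \ref{Sec:NormQ} and \ref{Sec:NormCM} contain the two norm arguments for open subsets of the line. We deduce Theorems \ref{Thm:Main1} and \ref{Thm:Main2} in section \ref{Sec:Covers}, and Theorem \ref{Thm:Main3} in section \ref{Sec:Sections}. The last section lists some questions that remain.

\tableofcontents

\section{About the completed multiplicative group}\label{Sec:Completion}

In this section $K$ is a number field. The results are known, and we include proofs in order to have them in the exact form required later. Density means Dirichlet density. If a set of finite places of $K$ has density one, then so has the set of places above it in any finite extension of $K$.

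\begin{para}
For a commutative group $M$ put $\widehat M:=\lim_n M/nM$. For each finite place $v$ of $K$ there are a localisation map $\widehat{K^\ast}\to\widehat{K_v^\ast}$ and a valuation $v:\widehat{K^\ast}\to\widehat\IZ$. The map $K_v^\ast\to\widehat{K_v^\ast}$ is injective, because $K_v^\ast$ is the product of $\IZ$ and a profinite group. We write $\mu(K)$ for the group of roots of unity in $K$.
\end{para}

\begin{lem}\label{Lem:Structure}
The map $K^\ast\to\widehat{K^\ast}$ is injective with torsion free cokernel, and the torsion subgroup of $\widehat{K^\ast}$ is $\mu(K)$. An element of $\widehat{K^\ast}$ whose valuations all vanish belongs to $\cO_K^\ast\otimes\widehat\IZ$.
\end{lem}

\begin{proof}
Let $I$ be the group of fractional ideals and $I_0$ the subgroup of principal ones. Both are free, so $K^\ast\simeq\cO_K^\ast\times I_0$, and $K^\ast$ is the product of $\mu(K)$ and a free group. A free group $M$ embeds in $\widehat M$, and $\widehat M$ is torsion free. If $x\in\widehat M$ satisfies $nx\in M$, then reduction modulo $n$ shows that $nx\in nM$, hence $x\in M$. This proves the first assertion.

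The valuations embed $\widehat I$ in a product of copies of $\widehat\IZ$. If $h$ is the class number, multiplication by $h$ on the torsion free group $\widehat{I_0}$ factors through $\widehat I$. Hence $\widehat{I_0}\to\widehat I$ is injective, which gives the second assertion.
\end{proof}

\begin{lem}\label{Lem:Sah}
For every $n\geq1$, the kernel of $K^\ast/K^{\ast n}\to K(\mu_n)^\ast/K(\mu_n)^{\ast n}$ is finite and annihilated by the order of $\mu(K)$.
\end{lem}

\begin{proof}
The kernel is $H^1(G,\mu_n)$, where $G=\Gal(K(\mu_n)|K)$ is viewed as a subgroup of $(\IZ/n\IZ)^\ast$. As $G$ is commutative, this finite group is annihilated by $g-1$ for every $g\in G$. These elements generate the same ideal of $\IZ/n\IZ$ as the order of $\mu_n(K)$.
\end{proof}

\begin{defn}\label{Def:Global}
Let $\Sigma$ be a set of finite places of $K$. A family $(y_v)_{v\in\Sigma}$ with $y_v\in K_v^\ast$ is \emph{global} if for every $n\geq1$ there exists $c\in K^\ast$ such that $y_v/c$ is an $n$--th power in $K_v$ for all $v\in\Sigma$.
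\end{defn}

\begin{lem}\label{Lem:Limit}
If $\Sigma$ has density one, every global family $(y_v)_{v\in\Sigma}$ consists of the localisations of an element of $\widehat{K^\ast}$.
\end{lem}

\begin{proof}
For given $n$, the classes in $K^\ast/K^{\ast n}$ of the elements $c$ in Definition \ref{Def:Global} form a coset of the group of classes which are trivial at all $v\in\Sigma$. By Chebotarev's theorem, a class trivial at all these places becomes trivial over $K(\mu_n)$. The coset is therefore finite by Lemma \ref{Lem:Sah}. An inverse limit of nonempty finite sets is nonempty.
\end{proof}

\begin{lem}\label{Lem:Chebotarev}
Let $\Sigma$ have density one, and let $\kappa_1,\ldots,\kappa_r$ be nontrivial elements of $\widehat{K^\ast}$. There is a place in $\Sigma$ at which all $\kappa_i$ have nontrivial localisation.
\end{lem}

\begin{proof}
A nontrivial torsion element is a root of unity, and is nontrivial at every finite place. So we may suppose that all $\kappa_i$ have infinite order. Choose $n$ such that the image of each $\kappa_i$ in $K^\ast/K^{\ast n}$ has order greater than $r\cdot\#\mu(K)$, and represent this image by $c_i\in K^\ast$. Let $M$ be the splitting field of the polynomials $T^n-c_i$ over $K$.

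By Lemma \ref{Lem:Sah}, each $c_i$ defines a Kummer character of $\Gal(M|K(\mu_n))$ of order greater than $r$. The $r$ kernels of these characters do not cover the group, so there is an element $\sigma$ of $\Gal(M|K(\mu_n))$ which moves every $n$--th root of every $c_i$. Chebotarev's theorem provides a place $v\in\Sigma$, unramified in $M$, for which $\sigma$ is a Frobenius element. No $c_i$ is an $n$--th power in $K_v$.
\end{proof}

\begin{para}\label{Par:Descent}
We shall use the following remark several times. Let $K'|K$ be a finite extension, let $z\in K'$ and $y\in K_v$, and suppose that $z=y$ in $K'_w$ for every place $w$ above $v$. Then $z\otimes1=1\otimes y$ in $K'\otimes_KK_v$, and hence $z$ belongs to $K$. Taking coordinates, we obtain the same statement for points of an affine variety over $K$.
\end{para}

\begin{prop}\label{Pro:Finite}
Let $\Sigma$ have density one, and let $(y_v)_{v\in\Sigma}$ be a global family. Suppose there is a nonzero polynomial $P\in K[T]$ such that $P(y_v)=0$ for all $v\in\Sigma$. Then there exists $z\in K^\ast$ with $y_v=z$ for all $v\in\Sigma$.
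\end{prop}

\begin{proof}
Let $K'$ be a splitting field of $P$ and let $\Sigma'$ be the set of its places above $\Sigma$. By Lemma \ref{Lem:Limit} there is an element $\kappa\in\widehat{K'^\ast}$ whose localisation at $w\in\Sigma'$ is $y_v$, where $v$ lies below $w$. Consider the elements $\kappa/z$ as $z$ runs through the nonzero roots of $P$. At each place of $\Sigma'$ one of them is trivial, so by Lemma \ref{Lem:Chebotarev} one of them is trivial in $\widehat{K'^\ast}$. For the corresponding root we have $y_v=z$ in $K'_w$ for all $w\in\Sigma'$, and we conclude by \ref{Par:Descent}.
\end{proof}

This proposition is the analogue for $\IG_m$ of Stoll's theorem on finite subschemes of abelian varieties (\cite{Stoll}, Theorem 3.11), and the proof is his. A version for all tori is given in \cite{LX}.

\section{Kummer points}\label{Sec:Kummer}

We fix a number field $k$ for the rest of the paper, and put $d:=[k:\IQ]$. In this section we extract from the Brauer--Manin condition and from finite abelian descent the only consequence that we shall use.

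\begin{defn}
Let $U$ be a variety over $k$ and let $\Sigma$ be a set of finite places of $k$. A family $(x_v)_{v\in\Sigma}$ with $x_v\in U(k_v)$ is a \emph{Kummer point} if the following holds for every finite extension $K|k$ and every invertible function $u$ on $U_K$: the values $u(x_v)\in K_w^\ast$, indexed by the places $w$ of $K$ above $\Sigma$, form a global family.
\end{defn}

\begin{para}
Morphisms of varieties send Kummer points to Kummer points. We say that a family $(x_v)_{v\in\Sigma}$ is \emph{rational} if there is a point $z\in U(k)$ with $x_v=z$ for all $v\in\Sigma$. We denote by $\bA_f$ the ring of finite ad\`eles of $k$.
\end{para}

\begin{prop}\label{Pro:Obstructions}
The image in $U(\bA_f)$ of any element of $U(\bA_k)^{\Br}$ is a Kummer point. So is every element of $U(\bA_\Sigma)^{\fab}$.
\end{prop}

\begin{proof}
Let $K$ and $u$ be as in the definition, and let $x\in U(\bA_k)^{\Br}$. For $\chi\in H^1(K,\IZ/n\IZ)$, the cup product of $\chi$ with the Kummer class of $u$ is an element $(\chi,u)$ of $\Br U_K$. Corestriction along the finite \'etale map $U_K\to U$ commutes with evaluation at points and preserves local invariants. Orthogonality of $x$ to $\cores(\chi,u)$ therefore reads
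$$\sum_w\inv_w\big(\chi,u(x_v)\big)=0,$$
where $w$ runs through all places of $K$ and $v$ is the place below $w$. As this holds for all $\chi$, the class of the id\`ele $u(x)$ lies in the kernel of the reciprocity map of $K$. That kernel is a divisible subgroup of the id\`ele class group (\cite{AT}, Chapter IX). Hence, for every $n$, the id\`ele $u(x)$ is the product of an element of $K^\ast$ and an $n$--th power.

For the second assertion, consider the $\mu_n$--torsor $y^n=u$ over $U_K$. Its Weil restriction along $U_K\to U$ is a torsor under $\Res_{K|k}\mu_n$. The twists of this torsor are indexed by $H^1(k,\Res_{K|k}\mu_n)=K^\ast/K^{\ast n}$. The point $x_v$ lifts to the twist indexed by $c$ precisely if $u(x_v)/c$ is an $n$--th power in $K\otimes_kk_v$.
\end{proof}

\section{Norms to the rational numbers}\label{Sec:NormQ}

The aim of this section is the following theorem, which is the case of Theorem \ref{Thm:Main1} to which all others will be reduced.

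\begin{thm}\label{Thm:Runge}
Let $U\subseteq\IP^1_k$ be the complement of $m$ distinct closed points $b_1,\ldots,b_m$, with $m>d$. Every Kummer point in $U(\bA_f)$ is rational.
\end{thm}

\begin{lem}\label{Lem:RationalQ}
Let $(y_p)$ be a global family indexed by all prime numbers, such that $y_p\in\IZ_p^\ast$ for almost all $p$. There exists $c\in\IQ^\ast$ with $y_p=c$ for all $p$.
\end{lem}

\begin{proof}
By Lemma \ref{Lem:Limit} the family comes from an element of $\widehat{\IQ^\ast}$. The valuations of this element are ordinary integers, and almost all vanish. After division by a rational number they all vanish, and the quotient is then $\pm1$ by Lemma \ref{Lem:Structure}.
\end{proof}

\begin{para}\label{Par:NormFunctions}
For $1\leq j\leq m$ choose a rational function $u_j$ on $\IP^1_k$ with divisor
$$\deg(b_j)\sum_{i\neq j}b_i\;-\;\Big(\sum_{i\neq j}\deg(b_i)\Big)\,b_j.$$
It is invertible on $U$, its only pole is $b_j$, and it vanishes at every other $b_i$. Let $R:=\Res_{k|\IQ}U$ be the Weil restriction, an affine variety over $\IQ$. Taking the norm of $u_j$ yields an invertible function $N_j$ on $R$. Over $\overline\IQ$ we have
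$$R=\prod_\sigma U^\sigma\subseteq(\IP^1)^d\qquad\text{and}\qquad N_j\big((y_\sigma)_\sigma\big)=\prod_\sigma u_j^\sigma(y_\sigma),$$
where $\sigma$ runs through the $d$ embeddings of $k$ in $\overline\IQ$.
\end{para}

\begin{lem}\label{Lem:FiniteFibres}
For all $c_1,\ldots,c_m\in\IQ^\ast$, the closed subscheme $Z$ of $R$ defined by the equations $N_j=c_j$ is finite.
\end{lem}

\begin{proof}
We work over $\overline\IQ$. Since $Z$ is affine, it suffices to show that it is closed in $(\IP^1)^d$. Suppose that $y=(y_\sigma)$ is a point of its closure which does not belong to $R$. Let $J$ be the set of indices $i$ such that $y_\sigma$ lies in $b_i^\sigma$ for some $\sigma$. This set is nonempty, and it has at most $d$ elements. As $m>d$, we can choose an index $j\notin J$. Every function $u_j^\sigma$ is regular at $y_\sigma$, and at least one of them vanishes there. Thus $N_j$ is regular at $y$ and takes the value $0$. On the other hand it takes the value $c_j$ at $y$ by continuity, a contradiction.
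\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Runge}]
Let $(x_v)\in U(\bA_f)$ be a Kummer point. For a prime number $p$, the points $x_v$ with $v|p$ together form a point $x_p\in R(\IQ_p)$, and
$$N_j(x_p)=\prod_{v|p}N_{k_v|\IQ_p}\big(u_j(x_v)\big).$$
The family $(N_j(x_p))_p$ is global, being the norm of a global family. Its members are units for almost all $p$, because $(x_v)$ is adelic. By Lemma \ref{Lem:RationalQ} there are rational numbers $c_j$ with $N_j(x_p)=c_j$ for all $p$ and $j$. So all $x_p$ lie on the finite scheme $Z$ of Lemma \ref{Lem:FiniteFibres}. The image of $Z_k$ under the canonical projection $R_k\to U$ is a finite subscheme of $U$ which contains every $x_v$.

Choose a finite extension $K|k$ over which the points $b_i$ split. As $m\geq2$, there is a coordinate $t$ on $\IP^1_K$ which is invertible on $U_K$. The values $t(x_v)\in K_w^\ast$ form a global family, and they are roots of one fixed nonzero polynomial. By Proposition \ref{Pro:Finite} they are all equal to a single element of $K^\ast$. Thus $(x_v)$ comes from a point of $U(K)$, which is defined over $k$ by \ref{Par:Descent}.
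\end{proof}

\section{Norms to CM fields}\label{Sec:NormCM}

In the preceding section we had to control the valuation of a norm at every prime. We now replace $\IG_m$ by the norm one torus of a CM field. This torus is anisotropic at the places fixed by complex conjugation, so no information is needed at those places.

Fix a CM field $F$ which is Galois over $\IQ$, and denote complex conjugation by a bar. It is central in $\Gal(F|\IQ)$, so a finite place $w$ of $F$ lies above $\Pi_F$ if and only if $w\neq\overline w$. The set $\Pi_F$ contains all primes which split completely in $F$. Consequently, in any number field containing $F$ the places above $\Pi_F$ have density one.

\begin{para}\label{Par:Dm}
Choose a nonzero element $\delta\in F$ with $\overline\delta=-\delta$, and a compositum $K$ of $k$ and $F$. The degree $e:=[K:F]$ is at most $d$. For an integer $m$ put
$$A_m:=\{a,\;a+\delta\;\mid\; a\in\IZ,\;m\leq a<m+2d\}\subseteq F.$$
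Let $D_m$ be the finite set of closed points of $\IA^1_k$ which is the image of $A_m\subseteq\IA^1(K)$. If $t$ is the coordinate on $\IA^1$, then $\alpha-t$ is invertible on $(\IA^1\setminus D_m)_K$ for all $\alpha\in A_m$. Every complex conjugate of the algebraic number $a+\delta$ has real part $a$. Hence $D_m$ and $D_{m'}$ are disjoint when $|m-m'|\geq2d$.
\end{para}

\begin{thm}\label{Thm:CM}
Every Kummer point in $(\IA^1\setminus D_m)(\bA_{\Sigma_F})$ is rational.
\end{thm}

\begin{lem}\label{Lem:RationalCM}
Let $\nu\in\widehat{F^\ast}$. Suppose that the valuations of $\nu$ at the places above $\Pi_F$ belong to $\IZ$, and that almost all of them vanish. Then $\nu/\overline\nu$ belongs to $F^\ast$.
\end{lem}

\begin{proof}
Put $\theta:=\nu/\overline\nu$. Its valuation at $w$ is $w(\nu)-\overline w(\nu)$, which is zero if $w=\overline w$. So all valuations of $\theta$ are integers, and almost all vanish. If $h$ is the class number of $F$, Lemma \ref{Lem:Structure} allows us to write $\theta^h=\lambda\varepsilon$ with $\lambda\in F^\ast$ and $\varepsilon\in\cO_F^\ast\otimes\widehat\IZ$. Since $\overline\theta=\theta^{-1}$, we get
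$$\theta^{2h}=(\lambda/\overline\lambda)\cdot(\varepsilon/\overline\varepsilon).$$
For a unit $\eta$ of $F$, the algebraic integer $\eta/\overline\eta$ has absolute value $1$ in every complex embedding, and is therefore a root of unity. It follows by $\widehat\IZ$--linearity that $\varepsilon/\overline\varepsilon\in\mu(F)$. Thus $\theta^{2h}\in F^\ast$, and $\theta\in F^\ast$ because $\widehat{F^\ast}/F^\ast$ is torsion free.
\end{proof}

\begin{lem}\label{Lem:Interpolation}
Let $(\theta_\alpha)_{\alpha\in A_m}$ be elements of $F$. Over any field containing $F$, there is at most one pair $(P,Q)$ of monic polynomials of degree $e$ such that
$$Q(\overline\alpha)\neq0\qquad\text{and}\qquad P(\alpha)=\theta_\alpha\,Q(\overline\alpha)\qquad\text{for all }\alpha\in A_m.$$
If such a pair exists over some field containing $F$, it has coefficients in $F$.
\end{lem}

\begin{proof}
Let $(P,Q)$ and $(P',Q')$ be two such pairs. The polynomials
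$$P(T)Q'(T)-P'(T)Q(T)\qquad\text{and}\qquad P(T+\delta)Q'(T-\delta)-P'(T+\delta)Q(T-\delta)$$
have degree less than $2e$, and they vanish at the $2d$ integers $a$ with $m\leq a<m+2d$. Both are therefore zero. The first identity says that $P/P'$ and $Q/Q'$ are the same rational function $\rho$. The second says that $\rho(T+\delta)=\rho(T-\delta)$. In characteristic zero, a rational function with a nonzero period is constant. Our polynomials being monic, we find $\rho=1$.

The pairs in question are the points of a scheme of finite type over $F$. If this scheme is nonempty, it has exactly one point over an algebraic closure of $F$. That point is Galois invariant, and by uniqueness it is the only point over any extension of $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:CM}]
Let $(x_v)_{v\in\Sigma_F}$ be an adelic Kummer point. For a place $v'$ of $K$ above $v\in\Sigma_F$, write $x_{v'}$ for $x_v$ viewed in $K_{v'}$. For a place $w$ of $F$ above $\Pi_F$, define
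$$P_w(T):=\prod_{v'|w}N_{K_{v'}|F_w}(T-x_{v'})\;\in F_w[T].$$
This is a monic polynomial of degree $e$, of which each $x_{v'}$ with $v'|w$ is a root. Complex conjugation induces an isomorphism $F_{\overline w}\to F_w$. Let $Q_w\in F_w[T]$ be the image of $P_{\overline w}$ under this isomorphism.

Fix $\alpha\in A_m$. The family $(\alpha-x_{v'})_{v'}$ is global over $K$, so its norm $(P_w(\alpha))_w$ is global over $F$. By Lemma \ref{Lem:Limit} there is an element $\nu_\alpha\in\widehat{F^\ast}$ whose localisation at each $w$ above $\Pi_F$ is $P_w(\alpha)$. The localisation of $\overline{\nu_\alpha}$ at $w$ is then $Q_w(\overline\alpha)$. Because $(x_v)$ is adelic, $P_w(\alpha)$ is a unit for almost all $w$. Lemma \ref{Lem:RationalCM} shows that $\theta_\alpha:=\nu_\alpha/\overline{\nu_\alpha}$ belongs to $F^\ast$. Since $F_w^\ast$ embeds in its completion, we obtain the equalities
$$P_w(\alpha)=\theta_\alpha\,Q_w(\overline\alpha)\qquad\text{in }F_w^\ast$$
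for all $\alpha\in A_m$ and all $w$ above $\Pi_F$.

The elements $\theta_\alpha$ do not depend on $w$. By Lemma \ref{Lem:Interpolation}, all the $P_w$ are equal to one polynomial $P\in F[T]$. The global family $(m-x_{v'})_{v'}$ is thus made up of roots of $P(m-T)$, and it is indexed by a set of places of $K$ of density one. By Proposition \ref{Pro:Finite} there is an element $z\in K$ with $x_{v'}=z$ for all $v'$. Finally, $z$ belongs to $k$ by \ref{Par:Descent}.
\end{proof}

\section{Open covers}\label{Sec:Covers}

We now pass from the line to arbitrary varieties, treating one coordinate at a time. We keep the notation of \ref{Par:Dm}.

\begin{proof}[Proof of Theorems \ref{Thm:Main1} and \ref{Thm:Main2}]
A variety is a finite union of affine open subvarieties, so it suffices to consider a closed subscheme $X$ of $\IA^n_k$. For $0\leq i\leq n$ put
$$W_i:=\IA^1\setminus D_{2di}\qquad\text{and}\qquad U_i:=X\cap W_i^{\,n}.$$
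The $U_i$ are affine and open in $X$. The $n+1$ sets $D_{2di}$ are pairwise disjoint, and a geometric point of $X$ has only $n$ coordinates. One of these sets therefore contains none of the coordinates. This shows that the $U_i$ cover $X$.

Let $x$ be the image in $U_i(\bA_f)$ of an element of $U_i(\bA_k)^{\Br}$. By Proposition \ref{Pro:Obstructions}, each coordinate of $x$ is a Kummer point in $W_i(\bA_f)$. The complement of $W_i$ in $\IP^1_k$ has more than $d$ closed points, so each coordinate is rational by Theorem \ref{Thm:Runge}. Hence $x$ comes from a point of $W_i^{\,n}(k)$. This point satisfies the equations of $X$, since it does so over the completions of $k$. This proves Theorem \ref{Thm:Main1}.

The same argument, with Theorem \ref{Thm:CM} in place of Theorem \ref{Thm:Runge}, shows that every element of $U_i(\bA_{\Sigma_F})^{\fab}$ is rational. Conversely, a rational point lifts to the twist of any torsor by its fibre over that point. This proves Theorem \ref{Thm:Main2}.
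\end{proof}

\section{Birational sections}\label{Sec:Sections}

Let $X$ be a geometrically integral variety over $k$, and let $s$ be a section of $\Gamma_{k(X)}\to\Gamma_k$. Denote by $L$ the fixed field of the image of $s$. It is algebraic over $k(X)$, and the restriction map $\Gamma_L\to\Gamma_k$ is an isomorphism. In this section we show that the local values of elements of $L$ are Kummer points, and deduce Theorem \ref{Thm:Main3}.

\begin{para}\label{Par:KummerIso}
For every finite extension $K|k$, the algebra $L\otimes_kK$ is a field $LK$, and $\Gamma_{LK}\to\Gamma_K$ is an isomorphism. By Kummer theory, the map
$$K^\ast/K^{\ast n}\longrightarrow(LK)^\ast/(LK)^{\ast n}$$
is bijective for every $n\geq1$. If $E$ is a field containing $k$, we use the term \emph{$E$--valued place} of $L$ for a place $L\to E\cup\{\infty\}$ which is the identity on $k$.
\end{para}

\begin{lem}\label{Lem:Geometric}
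The section $s$ is geometric if and only if $L$ has a $k$--valued place.
\end{lem}

\begin{proof}
Suppose that $\Gamma_L$ lies in the decomposition group of a valuation of $\overline L$ which is trivial on $k$ and has residue field $k$ on $k(X)$. The residue field of $\overline L$ is then $\overline k$. The group $\Gamma_L$ acts on it through the whole of $\Gamma_k$ and fixes the residue field of $L$, which is therefore $k$.

Conversely, extend a $k$--valued place of $L$ to $\overline L$. Its decomposition group in $\Gamma_L$ surjects onto $\Gamma_k$, so it is equal to $\Gamma_L$.
\end{proof}

\begin{para}\label{Par:Koenigsmann}
We need two facts about $p$--adically closed fields. First, a field whose absolute Galois group is isomorphic to that of a finite extension of $\IQ_p$ is $p$--adically closed (\cite{Koe95}, Theorem 4.1). Second, the algebraic closure of $\IQ$ in a $p$--adically closed field is $p$--adically closed of the same $p$--rank \cite{PR}. The existence statement in the next proposition is due to Koenigsmann, see \cite{Koe05} and \cite{Stix}.
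\end{para}

\begin{prop}\label{Pro:Places}
For every finite place $v$ of $k$, the field $L$ has a unique $k_v$--valued place $\pi_v$.
\end{prop}

\begin{proof}
Let $p$ be the residue characteristic of $v$, and let $k^h\subseteq\overline k$ be a henselisation of $k$ at $v$. The field $Lk^h$ has the same absolute Galois group as $k_v$, and the algebraic closure of $\IQ$ in it is $k^h$. By \ref{Par:Koenigsmann} it is $p$--adically closed. Its valuation ring $\cO$ induces on $k^h$ the unique henselian $p$--adic valuation, which is $v$. The equality of $p$--ranks gives $\cO/p^n\cO=\cO_v/p^n\cO_v$ for all $n$, where $\cO_v$ is the ring of integers of $k_v$. The resulting homomorphism $\cO\to\cO_v$ has kernel $\bigcap_np^n\cO$, which is the maximal ideal of the valuation ring $\cO[1/p]$. It thus extends to a $k_v$--valued place of $Lk^h$, and we restrict this place to $L$.

Now let $\pi$ and $\pi'$ be two $k_v$--valued places of $L$, and let $f\in L$. After applying an element of $\mathrm{PGL}_2(k)$ to $f$, we may suppose that $\pi(f)$ and $\pi'(f)$ are finite and nonzero. By \ref{Par:KummerIso} we can write $f=cg^n$ with $c\in k^\ast$ and $g\in L^\ast$, for any $n$. So $\pi(f)/\pi'(f)$ is an $n$--th power in $k_v$ for every $n$, and hence equals $1$.
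\end{proof}

For $t\in L$ we put $t_v:=\pi_v(t)\in\IP^1(k_v)$. For $t\in k(X)$, these are the values referred to in the introduction.

\begin{lem}\label{Lem:SectionKummer}
Let $t\in L$, let $U$ be an open subvariety of $\IP^1_k$, and let $\Sigma$ be a set of finite places such that $t_v\in U(k_v)$ for all $v\in\Sigma$. Then $(t_v)_{v\in\Sigma}$ is a Kummer point of $U$.
\end{lem}

\begin{proof}
We may suppose that $\Sigma$ is nonempty. Let $K|k$ be finite, let $u$ be invertible on $U_K$, and let $n\geq1$. For $v\in\Sigma$ let $R_v\subseteq L$ be the valuation ring of $\pi_v$. The element $t$ defines a morphism $\spec R_v\to\IP^1_k$. It maps the closed point into $U$, so it factors through $U$. Hence $u(t)$ is a unit of $R_v\otimes_kK$.

By \ref{Par:KummerIso} we can write $u(t)=cg^n$ with $c\in K^\ast$ and $g\in LK$, independently of $v$. The ring $R_v\otimes_kK$ is \'etale over $R_v$, so it is integrally closed in $LK$ and contains $g$. Applying the homomorphism $R_v\otimes_kK\to k_v\otimes_kK$ induced by $\pi_v$, we see that $u(t_v)/c$ is an $n$--th power in $K_w$ for every $w$ above $v$.
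\end{proof}

\begin{lem}\label{Lem:Propagate}
Let $E$ be a field between $k$ and $L$ over which $L$ is algebraic. Suppose that the places $\pi_v$ with $v\in\Sigma_F$ all restrict to one and the same $k$--valued place $\pi$ of $E$. Then $s$ is geometric.
\end{lem}

\begin{proof}
Let $f\in L$, and choose a nonzero binary form over $E$ which vanishes at $(f:1)$. Dividing by a coefficient of smallest valuation, we may suppose that $\pi$ is finite on all coefficients and nonzero on at least one. Applying $\pi_v$, we find that the points $f_v$ with $v\in\Sigma_F$ all lie in one finite subscheme $Z$ of $\IP^1_k$. After applying an element of $\mathrm{PGL}_2(k)$ to $f$, we may suppose that $Z$ is contained in $\IG_m$.

Let $K$ be a compositum of $k$ and $F$. By Lemma \ref{Lem:SectionKummer}, the $f_v$ form a global family over $K$, indexed by the places above $\Pi_F$. These places have density one. Proposition \ref{Pro:Finite} and \ref{Par:Descent} now show that $f_v$ belongs to $k$. As $f$ was arbitrary, $\pi_v$ is a $k$--valued place of $L$ for any $v\in\Sigma_F$, and Lemma \ref{Lem:Geometric} applies.
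\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main3}]
If $s$ is geometric, then $L$ has a $k$--valued place $\pi$. By the uniqueness in Proposition \ref{Pro:Places} we have $\pi_v=\pi$ for all $v$. For every $t\in k(X)$, the family $(t_v)$ is then the rational point $\pi(t)$ of $\IP^1$. It is an adelic point of $\IP^1\setminus b$ for every closed point $b\neq\pi(t)$.

For the converse, let $t\in k(X)$ be $\Sigma_F$--adelic. We claim that $(t_v)_{v\in\Sigma_F}$ is a rational point of $\IP^1$. Let $B$ be the finite set of closed points $b$ for which this family is not an adelic point of $\IP^1\setminus b$. After applying an element of $\mathrm{PGL}_2(k)$ to $t$, we may suppose that $\infty\notin B$. By \ref{Par:Dm} there is an integer $m$ such that $D_m$ does not meet $B$. The family $(t_v)_{v\in\Sigma_F}$ is then an adelic point of $\IA^1\setminus D_m$, and it is a Kummer point by Lemma \ref{Lem:SectionKummer}. The claim follows from Theorem \ref{Thm:CM}.

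If every $t\in k(X)$ is $\Sigma_F$--adelic, the claim shows that Lemma \ref{Lem:Propagate} applies with $E=k(X)$. Suppose finally that $X$ is a curve and that one nonconstant function $t$ is $\Sigma_F$--adelic. The claim provides a point $z\in\IP^1(k)$ with $t_v=z$ for all $v\in\Sigma_F$. Each of these $\pi_v$ restricts on $k(t)$ to evaluation at $z$, so Lemma \ref{Lem:Propagate} applies with $E=k(t)$.
\end{proof}

\section{Open questions and problems}\label{Sec:Open}

I end with three questions which the method does not answer. The first concerns the number of points removed in Theorem \ref{Thm:Runge}. Two points are not enough in general: if $\cO_k^\ast$ is infinite, every element of its closure in the finite id\`eles is a Kummer point of $\IG_m$.

\begin{que}
Is every adelic Kummer point of $\IP^1\setminus\{0,1,\infty\}$ rational, over every number field?
\end{que}

This is closely related to Skolem's conjecture on exponential equations, and to the conjecture of Harari and Voloch on integral points of rational curves \cite{HV}. In those conjectures one also discards an arbitrary finite set of places. Theorem \ref{Thm:Main2} allows this, but the field $F$, and with it the cover, then depends on the discarded set.

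\begin{que}
Does every variety have a finite open cover whose members $U$ satisfy $U(\bA_\Sigma)^{\fab}=U(k)$ for all cofinite sets $\Sigma$ of finite places at once?
\end{que}

By Theorem \ref{Thm:Main3}, the birational section conjecture for curves over $k$ is equivalent to a positive answer to the last question.

\begin{que}
Let $X$ be a curve over $k$ and let $s$ be a section of $\Gamma_{k(X)}\to\Gamma_k$. Do there exist a nonconstant function $t\in k(X)$ and a Galois CM field $F$ such that $t$ is $\Sigma_F$--adelic for $s$?
\end{que}

\end{document}
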